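\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\C}{\mathbb C}
\newcommand{\col}{\operatorname{col}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Undecidability of the von Neumann inequality]
{Undecidability of the von Neumann inequality\\ and of contractive determinantal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a polynomial with integer coefficients satisfies the von Neumann inequality for commuting contractions. We also prove that no algorithm decides whether a polynomial $p$ with rational coefficients and no zeros in the unit polydisk has a representation
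$$p=\det(I-KZ),$$
where $K$ is a contraction and $Z$ is a diagonal matrix of coordinate variables. Both results hold for multi-affine polynomials in a fixed number of variables, of total degree three and five, respectively. Moreover, the Schur--Agler cubics do not form a semialgebraic set, and the minimal size of $K$ has no computable bound.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We study two questions about polynomials in $z=(z_1,\ldots,z_d)$. The first is whether a polynomial $p$, $p(0)=1$, has a \emph{contractive determinantal representation}
\begin{equation}\label{eq:repr}
p(z)=\det(I-KZ),\qquad \|K\|\le1,
\end{equation}
where $Z=\bigoplus_{i=1}^dz_iI_{n_i}$ and the multiplicities $n_i$ are not prescribed. The second is whether a polynomial $f$ satisfies the \emph{von Neumann inequality}
\begin{equation}\label{eq:vN}
\|f\|_{\mc A}\le\|f\|_\infty.
\end{equation}
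Here $\|f\|_\infty$ is the supremum norm on the polydisk $\mathbb D^d$, and $\|f\|_{\mc A}$ is the supremum of $\|f(T)\|$ over all $d$-tuples $T$ of commuting strict contractions on a Hilbert space. For polynomials, the word ``strict'' may be dropped. Functions with $\|f\|_{\mc A}\le1$, scalar or matrix-valued, form the \emph{Schur--Agler class} \cite{Agler}.

The two questions were tied together by Grinshpan, Kaliuzhnyi-Verbovetskyi, and Woerdeman \cite{GKW}. They asked how the size and norm of $K$ reflect the properties of $p$, and proposed \eqref{eq:repr} as an approach to \eqref{eq:vN}. As in \cite{GKW}, a polynomial is \emph{semi-stable} if it has no zeros in $\mathbb D^d$, and \emph{stable} if it has none in $\overline{\mathbb D}^d$. We call it \emph{multi-affine} if it has degree at most one in each variable.

Semi-stability is necessary for \eqref{eq:repr}, and it is sufficient when $d\le2$ \cite{Kummert,GKVW2}. For every $d$, irreducible stable polynomials admit \eqref{eq:repr} \cite{GKVW}. The inequality \eqref{eq:vN} holds for $d\le2$ \cite{vN,Ando} and can fail for $d\ge3$ \cite{Varo}. According to the recent preprint \cite{Triples}, it does not even hold up to a constant.

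There remains the problem of telling whether a given function is Schur--Agler; see, e.g., the discussion in \cite{KneseSymm}. Finite semidefinite criteria are known for rational inner functions \cite{KneseRIF} and for homogeneous polynomials \cite{HW}. For general polynomials, it is enough to test matrices of all sizes \cite{KneseNil,HW}, and the strict inequality $\|f\|_{\mc A}<1$ can be certified by a factorization \cite{BP}. We show that there is no effective criterion in general, for either question. Namely, there is an integer $d_0$ such that, for every $d\ge d_0$:
\begin{enumerate}
\item[(i)] no algorithm decides whether a multi-affine cubic in $\mathbb Z[z_1,\ldots,z_d]$ satisfies \eqref{eq:vN} (Corollary \ref{cor:vN});
\item[(ii)] the Schur--Agler cubics in $d$ variables do not form a semialgebraic set, so no semidefinite program and no fixed matrix size describes them (Corollary \ref{cor:semialg});
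\item[(iii)] no algorithm decides whether a semi-stable multi-affine quintic in $\mathbb Q[z_1,\ldots,z_d]$ admits \eqref{eq:repr}, and the minimal size of $K$ has no computable bound (Corollary \ref{cor:det}).
\end{enumerate}
Our $d_0$ is large, and we do not settle the case $d=3$. For matrix-valued polynomials of degree one, $24$ variables suffice in (i).

The closest earlier undecidability theorem known to us is that of Mehta, Slofstra, and Zhao \cite{MSZ}, on positivity in tensor products of free algebras; see also \cite{FNT}. It concerns polynomials in noncommuting variables and their adjoints. In \eqref{eq:vN} the variables commute, no adjoints occur, and here the degree is fixed, so a different mechanism is needed. Ours is that finitely many conditions of the form $\|T_ix\|=\|x\|$ can force infinitely many others.

In Section \ref{sec:fact}, we express the rule behind this as an inequality for factorizations. In Section \ref{sec:machines}, we use it to simulate a counter machine. The machine is first written as a linear system of $q$-difference equations, a step suggested by the undecidability of linear partial differential equations \cite{DL}. In Section \ref{sec:pencils}, the simulation is packed into a linear pencil. In Section \ref{sec:scalar}, the pencil is replaced by a scalar cubic, using variants of the constructions of Parrott \cite{Parrott} and Varopoulos \cite{Varo}. In Section \ref{sec:det}, we pass to determinants, using the linearization of \cite{GKW} in one direction and a boundary expansion of Julia--Carath\'eodory type in the other.

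\section{Contractive factorizations}\label{sec:fact}

Let $\mc F$ be the class of matrix polynomials of the form
\begin{equation}\label{eq:prod}
C_0L_1(z)C_1\cdots L_t(z)C_t,
\end{equation}
where the $C_j$ are constant contractions and the $L_j$ are diagonal, with diagonal entries in $\{1,z_1,\ldots,z_d\}$. This class is closed under products, direct sums, and transposition, and its members are Schur--Agler. We write $\col(A,B)$ for $A$ stacked on $B$.

It is convenient to put $z_0=0$ and $T_0=0$. An \emph{exchange family} is a tuple $\nu_0,\ldots,\nu_d$ of seminorms on the space $\C^{1\times m}[z]$ of polynomial rows, with values in $[0,\infty]$, such that
\begin{equation}\label{eq:exch}
\max\{\nu_j(h),\nu_i(z_jh)\}\le2\max\{\nu_i(h),\nu_j(z_ih)\},\qquad 0\le i,j\le d.
\end{equation}
The guiding example is $\nu_i(h)=\|(I-T_i^*T_i)^{1/2}h(T)v\|$, for commuting contractions $T_i$ on $\mc H$ and $v\in\mc H^m$. There, $\nu_i(h)^2+\nu_j(z_ih)^2$ is symmetric in $i$ and $j$. Taking one of the indices in \eqref{eq:exch} to be zero gives
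\begin{equation}\label{eq:exch0}
\nu_i(h)\le2\nu_0(h),\quad \nu_0(z_ih)\le2\nu_0(h),\quad \nu_0(h)\le2\max\{\nu_i(h),\nu_0(z_ih)\}.
\end{equation}

\begin{thm}\label{thm:gauge}
Let $P\in\mc F$ have $m$ columns. For $0\le i\le d$, let $\mc B_i$ be the set of $h\in\C^{1\times m}[z]$ for which there are matrix polynomials $A,B$ with
$$P=A\col(z_ih,B),\qquad A\in\mc F,\qquad \col(h,B)\in\mc F.$$
Then the sets $\mc B_i$ are absolutely convex, and their Minkowski functionals form an exchange family. Moreover, $h\in\mc B_0$ if and only if $\col(h,P)\in\mc F$.
\end{thm}

\begin{proof}
The last assertion is immediate from $z_0=0$. Taking $B=P$ shows that $0\in\mc B_i$.

Let $h_1,h_2\in\mc B_i$, with corresponding $A_1,B_1$ and $A_2,B_2$, and let $c_1,c_2\ne0$ satisfy $|c_1|+|c_2|\le1$. Put $\theta_k=|c_k|/(|c_1|+|c_2|)$ and
$$H=\col(\sqrt{\theta_1}h_1,\sqrt{\theta_2}h_2),\qquad B=\col(\sqrt{\theta_1}B_1,\sqrt{\theta_2}B_2).$$
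Then $\col(H,B)\in\mc F$, and $P=\theta_1P+\theta_2P=A\col(z_iH,B)$ with $A\in\mc F$. The row $(c_1/\sqrt{\theta_1},c_2/\sqrt{\theta_2})$ is contractive, so it is the first row of a $3\times2$ isometry $U$. Replace $H$ by $UH$ and $A$ by $A(U^*\oplus I)$. Multiply the last two rows of $UH$ by $z_i$ and join them to $B$. This shows that $c_1h_1+c_2h_2\in\mc B_i$.

To prove \eqref{eq:exch}, suppose that $h\in\mc B_i$ and $z_ih\in\mc B_j$. Then
$$P=A_1\col(z_ih,B_1)=A_2\col(z_iz_jh,B_2),\qquad \Gamma:=\tfrac1{\sqrt2}\col(h,B_1,z_ih,B_2)\in\mc F.$$
Interchanging the first and third block rows of $(z_iz_j\oplus I)\Gamma$, and then applying $\frac1{\sqrt2}\begin{bmatrix}A_1&A_2\end{bmatrix}\in\mc F$, gives $P$. Hence
$$P=A(z_i\oplus I)(z_j\oplus I)\Gamma,\qquad A\in\mc F.$$
It follows that $h/\sqrt2\in\mc B_j$ and $z_jh/\sqrt2\in\mc B_i$.
\end{proof}

\section{Isometry systems and counter machines}\label{sec:machines}

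An \emph{isometry system} is a tuple $\mc R=(R_0,\ldots,R_d)$ of finite lists of rows in $\C^{1\times m}[z]$. Let $g$ denote the first unit row. We call $\mc R$ \emph{$L$-rigid} if $\nu_0(g)\le L$ for every exchange family such that $\nu_i\le1$ on $R_i$ for all $i$. A \emph{model} of $\mc R$ consists of commuting contractions $T_1,\ldots,T_d$ on a Hilbert space $\mc H$, all of spectral radius less than one, and of $v\in\mc H^m$ such that $g(T)v\ne0$ and
$$\|T_ih(T)v\|=\|h(T)v\|,\qquad h\in R_i,\quad 0\le i\le d.$$
For $i=0$, the last condition says that $h(T)v=0$.

For $\alpha\in\mathbb Z^k$, put $|\alpha|=\sum|\alpha_i|$. A \emph{$k$-counter machine} has a finite set of states, including an initial state $s_1$ and two terminal states, $\mathrm{acc}$ and $\mathrm{rej}$. Each nonterminal state $s$ comes with an index $i(s)$ and two moves $(s',\beta')$, $(s'',\beta'')$, where $|\beta'|,|\beta''|\le1$. From a configuration $(s,\alpha)$, the machine passes to $(s',\alpha+\beta')$ if $\alpha_{i(s)}=0$, and to $(s'',\alpha+\beta'')$ otherwise. It \emph{accepts} or \emph{rejects} $n\in\mathbb N_0$ if its run from $(s_1,(n,0,\ldots,0))$ reaches $\mathrm{acc}$ or $\mathrm{rej}$, respectively.

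Put $q=(3+4\sqrt{-1})/5$. This point of the unit circle $\mathbb T$ is not a root of unity, since it is not an algebraic integer. For $l\ne0$, the number $5^{|l|}(q^l-1)$ is a nonzero Gaussian integer, so
\begin{equation}\label{eq:liouville}
|q^l-1|\ge5^{-|l|}.
\end{equation}

\begin{thm}\label{thm:machine}
For every $k$-counter machine, there are a constant $C\ge1$ and an isometry system $\mc R(\tau)$ in $10k+1$ variables, whose coefficients are affine functions of $\tau\in\mathbb T$ over $\mathbb Q(\sqrt{-1})$, such that $z_1g\in R_0$ and:
\begin{enumerate}
\item[(i)] if the machine accepts $n$, then $\mc R(q^n)$ is $C5^n$-rigid;
\item[(ii)] if the machine rejects $n$, then $\mc R(q^n)$ has a model.
\end{enumerate}
\end{thm}

We first construct the system, and then prove two lemmas about it.

\medskip\noindent\textbf{The equations of the machine.}
Add a state $s_0$, with $i(s_0)=1$ and the moves $(s_1,0)$ and $(s_0,(1,0,\ldots,0))$. Put $\tau_{s_0}=\tau$, and $\tau_s=1$ for the other nonterminal states. Replace the test $\alpha_{i(s)}=0$ by the test $q^{\alpha_{i(s)}}=\tau_s$. When $\tau=q^n$, the new machine, started at $(s_0,0)$, counts up to $n$ and then performs the run of the old machine on the input $n$.

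Let $V$ be the free module over $\C[x_1^{\pm1},\ldots,x_k^{\pm1}]$ with a generator $e_s$ for each state, and three more generators $e_s^1,e_s^2,e_s^3$ for each nonterminal state. Let $\overline V$ be its Hilbert completion, in which the monomial multiples of the generators are orthonormal. Define two commuting unitary representations $X_1,X_2$ of $\mathbb Z^k$ as follows. The operator $X_1^\alpha$ is multiplication by $x^\alpha$. The operator $X_2^\alpha$ is multiplication by $q^{\alpha_{i(s)}}x^\alpha$ on the summands generated by $e_s^2$ and $e_s^3$, and by $x^\alpha$ on the others.

Let $\lambda\in(0,1)$ be a rational number, to be chosen later, and put
$$r_s'=e_s-\lambda x^{\beta'}e_{s'},\qquad r_s''=e_s-\lambda x^{\beta''}e_{s''}.$$
With $s$ running over the nonterminal states, form the lists
$$W_1=\{e_{\mathrm{acc}},\ e_s^1-e_s^2,\ r_s''-e_s^3\},\qquad W_2=\{r_s'+\tau_se_s^1-e_s^2,\ \tau_sr_s''-e_s^3\}.$$
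For $\theta=q^{\alpha_{i(s)}}$, we have
\begin{equation}\label{eq:tests}
\begin{aligned}
X_2^\alpha(r_s'+\tau_se_s^1-e_s^2)-\theta X_1^\alpha(e_s^1-e_s^2)&=x^\alpha r_s'+(\tau_s-\theta)x^\alpha e_s^1,\\
X_2^\alpha(\tau_sr_s''-e_s^3)-\theta X_1^\alpha(r_s''-e_s^3)&=(\tau_s-\theta)x^\alpha r_s''.
\end{aligned}
\end{equation}

\medskip\noindent\textbf{The isometry system.}
Let
$$\Lambda=\C[\sigma_1,\sigma_2,c]/(\sigma_1^3,\sigma_2^3,\sigma_1\sigma_2,c^2),\qquad M=\C g\oplus(\Lambda\otimes V).$$
Our $10k+1$ variables are named $c=z_1$, $y_\beta$, and $z_{j,\beta,a}$, where $\beta\in\mathbb Z^k$, $|\beta|=1$, $j\in\{1,2\}$, and $a\in\{0,\frac18\}$. Lists and seminorms will be indexed by these names. The variables act on $M$ by commuting operators: all of them annihilate $g$, and for $u\in\Lambda\otimes V$,
$$c\cdot u=cu,\qquad y_\beta\cdot u=\tfrac14x^\beta u,\qquad z_{j,\beta,a}\cdot u=\varphi_a(\sigma_j)X_j^\beta u,\qquad \varphi_a(\sigma)=\frac{\sigma-a}{1-a\sigma}.$$

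Call $e\in M$ \emph{basic} if it is $g$ or the product of a nonzero monomial of $\Lambda$ and a generator of $V$. Identify the basic vectors with the unit rows of $\C^{1\times m}[z]$. Let $(4y)^\alpha$ be the product of the factors $4y_\beta$ over the steps $\beta$ of a shortest lattice path from $0$ to $\alpha$. Define a $\C$-linear map $\pi\colon M\to\C^{1\times m}[z]$ by $\pi(g)=g$ and $\pi(x^\alpha e)=(4y)^\alpha e$ for basic $e\ne g$. The system $\mc R(\tau)$ consists of the following lists.
\begin{itemize}
\item $R_0$ contains $\zeta e-\pi(\zeta\cdot e)$, for all variables $\zeta$ and basic $e$, and $16y_\beta y_{-\beta}e-e$, for all $\beta$ and basic $e\ne g$.
\item $R_c$ contains $\pi(g-e_{s_0})$, and $\pi(\sigma_j^lw)$ for $j=1,2$, $w\in W_j$, and $l=0,1,2$.
\item $R_{z_{j,\beta,a}}$ contains $\pi\big(c(1-a\sigma_j)\sigma_j^lX_j^\alpha w\big)$ for $w\in W_j$, $l=0,1$, and $\alpha\in\{0,-\beta\}$.
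\item $R_{y_\beta}$ is empty.
\end{itemize}
In particular, $cg\in R_0$. The first lemma says that the conditions in $R_c$ spread over all of $\mathbb Z^k$.

\begin{lem}\label{lem:spread}
There is $C_0\ge1$, independent of $\lambda$ and $\tau$, such that every exchange family with $\nu_i\le1$ on $R_i$ for all $i$ satisfies
$$\nu_c\big(\pi(X_j^\alpha w)\big)\le C_0^{|\alpha|+1},\qquad j=1,2,\quad w\in W_j,\quad\alpha\in\mathbb Z^k.$$
\end{lem}

\begin{proof}
We write $C$ for constants that depend only on the machine, and $[u]_\zeta$ for $\nu_\zeta(\pi(u))$. For a variable $\zeta$ and a basic $e\ne g$,
$$\zeta\pi(x^\alpha e)-\pi(\zeta\cdot x^\alpha e)=(4y)^\alpha\big(\zeta e-\pi(\zeta\cdot e)\big)+\big((4y)^\alpha\pi(\zeta\cdot e)-\pi(x^\alpha(\zeta\cdot e))\big).$$
The vector $\zeta\cdot e$ is a combination of vectors $x^\beta e'$ with $|\beta|\le1$. Each difference $(4y)^\alpha(4y)^\beta e'-(4y)^{\alpha+\beta}e'$ is either zero or $(4y)^{\alpha+\beta}(16y_\beta y_{-\beta}e'-e')$. By \eqref{eq:exch0}, the value of $\nu_0$ on the displayed row is therefore at most $C8^{|\alpha|}$. Now \eqref{eq:exch} and \eqref{eq:exch0} give, for any variables $\zeta,\zeta'$,
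\begin{equation}\label{eq:exchM}
\max\{[u]_{\zeta'},[\zeta'\cdot u]_\zeta\}\le2\max\{[u]_\zeta,[\zeta\cdot u]_{\zeta'}\}+C8^{|\alpha|},
\end{equation}
whenever $u$ is a combination, with bounded coefficients, of vectors $x^\gamma e$ with $|\gamma-\alpha|\le1$.

Fix $j$ and $w\in W_j$. Write $\sigma=\sigma_j$, $z_{\beta,a}=z_{j,\beta,a}$, $w_\alpha=X_j^\alpha w$, and
$$E(\alpha,\beta)=\max_{a}\max_{l=0,1}\,[c(1-a\sigma)\sigma^lw_\alpha]_{z_{\beta,a}}.$$
Apply \eqref{eq:exchM} to $\zeta=z_{\beta,a}$, $\zeta'=z_{\gamma,b}$, and $u=c(1-a\sigma)(1-b\sigma)w_\alpha$. Here
$$\zeta\cdot u=c(\sigma-a)(1-b\sigma)w_{\alpha+\beta},\qquad \zeta'\cdot u=c(1-a\sigma)(\sigma-b)w_{\alpha+\gamma}.$$
The two polynomials $1-a\sigma$ span the polynomials of degree at most one, and so do the two polynomials $\sigma-b$. Letting $a$ and $b$ vary, we obtain
\begin{equation}\label{eq:flip}
\max\{E(\alpha,\gamma),E(\alpha+\gamma,\beta)\}\le C\big(E(\alpha,\beta)+E(\alpha+\beta,\gamma)+8^{|\alpha|}\big).
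\end{equation}
Thus a bound along a lattice path of two steps gives a bound along the path with the steps interchanged.

Put $F(\alpha)=\max_\beta\max\{E(\alpha,\beta),E(\alpha+\beta,-\beta)\}$, so that $F(0)\le1$. Applying \eqref{eq:flip} to the path $\alpha+\gamma\to\alpha\to\alpha+\beta$ bounds $E(\alpha+\gamma,\beta)$. Applying it to $\alpha+\beta\to\alpha\to\alpha+\gamma$ bounds $E(\alpha+\gamma+\beta,-\beta)$. Hence
$$F(\alpha+\gamma)\le C\big(F(\alpha)+8^{|\alpha|}\big),\qquad|\gamma|=1.$$

Finally, put $G(\alpha)=\max_{l=0,1,2}[\sigma^lw_\alpha]_c$, so that $G(0)\le1$. Apply \eqref{eq:exchM} to $\zeta=c$, $\zeta'=z_{\gamma,a}$, and $u=(1-a\sigma)\sigma^lw_\alpha$, $l=0,1$. Then $\zeta'\cdot u=(\sigma-a)\sigma^lw_{\alpha+\gamma}$, and the polynomials $(\sigma-a)\sigma^l$ span those of degree at most two. Therefore
$$G(\alpha+\gamma)\le C\big(G(\alpha)+F(\alpha)+8^{|\alpha|}\big),\qquad|\gamma|=1.$$
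The lemma follows by induction on $|\alpha|$.
\end{proof}

\begin{lem}\label{lem:model}
Suppose that a bounded linear functional $\ell$ on $\overline V$ vanishes on all the vectors $X_j^\alpha w$, $w\in W_j$, and that $\ell(e_{s_0})\ne0$. Then $\mc R(\tau)$ has a model.
\end{lem}

\begin{proof}
We may assume that $\|\ell\|=1$. Let $U_j$ be the closed span of the vectors $X_j^\alpha w$, $w\in W_j$, and let $Q_j$ be the orthogonal projection onto $U_j$. It commutes with $X_j$. Write an element of $\mc H=\C g\oplus(\Lambda\otimes\overline V)$ as
$$u=\kappa g+\sum_{r=0}^1c^r\Big(u_r+\sum_{j,l=1}^2\sigma_j^lu_{rjl}\Big),$$
and set
$$\|u\|^2=|\ell(u_0+\kappa e_{s_0})|^2+\sum_{r=0}^1\Big(\|u_r\|^2+\sum_{j,l=1}^2\big(\|Q_ju_{rjl}\|^2+4^{-l}\|(I-Q_j)u_{rjl}\|^2\big)\Big).$$
This Hilbert norm is equivalent to the standard one. The variables thus act on $\mc H$ by commuting bounded operators $T$, of spectral radius at most $\frac14$. The action of $c$ is contractive. Each $X_j^\beta$, extended by zero on $g$, has norm at most $4$, so $y_\beta$ acts contractively too.

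To treat $z_{j,\beta,a}$, split $\mc H$ into three subspaces, each invariant under $\sigma_j$ and $X_j^\beta$. They are mutually orthogonal because $\ell$ vanishes on $U_j$.
\begin{itemize}
\item On the sum of the spaces $c^r\sigma_j^lU_j$, $0\le l\le2$, the norm is the standard one. There $X_j^\beta$ is unitary, and $\sigma_j$, hence also $\varphi_a(\sigma_j)$, is a contraction.
\item On the sum of $\C g$ and the spaces $c^r\sigma_j^lU_j^\perp$, $0\le l\le2$, we have $\|X_j^\beta\|\le\sqrt2$ and $\|\sigma_j\|\le\frac12$. Hence $\|\varphi_a(\sigma_j)\|\le(\frac12+\frac18)/(1-\frac1{16})=\frac23$.
\item On the sum of the spaces $c^r\sigma_{3-j}^l\overline V$, $l=1,2$, the variable acts as $-aX_j^\beta$, which has norm at most $\frac12$.
\end{itemize}
So all the variables act contractively.

Let $v\in\mc H^m$ be the column of basic vectors. Then $\pi(u)(T)v=u$ for $u\in M$, the rows of $R_0$ annihilate $v$, and $g\ne0$. The operator $c$ preserves the norms of $g-e_{s_0}$ and of $\sigma_j^lw$, since the term containing $\ell$ vanishes on these vectors. Finally, for $u\in U_j$ and $l=0,1$, the variable $z_{j,\beta,a}$ maps $c(1-a\sigma_j)\sigma_j^lu$ to $c(\sigma_j-a)\sigma_j^lX_j^\beta u$. Both vectors have norm $\sqrt{1+a^2}\,\|u\|$.
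\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:machine}]
Fix $\lambda\le1/(10C_0)$, and let $\tau=q^n$.

(i) Take an exchange family as in Lemma \ref{lem:spread}. Put $u_t=x^\alpha e_s$, where $(s,\alpha)$ is the configuration reached from $(s_0,0)$ after $t$ steps; thus $|\alpha|\le t$. If $s$ is nonterminal, then $u_t-\lambda u_{t+1}$ equals $x^\alpha r_s'$ when $\theta=\tau_s$, and $x^\alpha r_s''$ otherwise. By \eqref{eq:tests}, \eqref{eq:liouville}, and Lemma \ref{lem:spread},
$$[u_t-\lambda u_{t+1}]_c\le2\cdot5^{n+t}C_0^{t+1}.$$
At the final step $s=\mathrm{acc}$, so $[u_t]_c\le C_0^{t+1}$. Telescoping gives
$$[e_{s_0}]_c\le2C_05^n\sum_{t\ge0}(5\lambda C_0)^t\le4C_05^n,$$
whatever the length of the run. Hence $\nu_c(g)\le1+4C_05^n$. Since $\nu_0(cg)\le1$, the last inequality in \eqref{eq:exch0} yields $\nu_0(g)\le10C_05^n$.

(ii) Let the run from $(s_0,0)$ end at $(\mathrm{rej},\alpha^*)$. Put $\ell(x^\alpha e_s)=\lambda^t$ if the run from $(s,\alpha)$ ends at $(\mathrm{rej},\alpha^*)$ after $t\ge0$ steps, and $\ell(x^\alpha e_s)=0$ if there is no such $t$. Then $\ell(e_{s_0})\ne0$ and $\ell(x^\alpha e_{\mathrm{acc}})=0$. Moreover, $\ell(x^\alpha r_s')=0$ when $\theta=\tau_s$, and $\ell(x^\alpha r_s'')=0$ otherwise. Set
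$$\ell(x^\alpha e_s^1)=\ell(x^\alpha e_s^2)=\frac{\ell(x^\alpha r_s')}{\theta-\tau_s},\qquad\ell(x^\alpha e_s^3)=\ell(x^\alpha r_s''),$$
where the fraction is read as zero if $\theta=\tau_s$. Then $\ell$ vanishes on $X_1^\alpha W_1$, and by \eqref{eq:tests} also on $X_2^\alpha W_2$. Since $t\ge|\alpha-\alpha^*|$, the estimate \eqref{eq:liouville} shows that all the values just defined are $O((5\lambda)^{|\alpha|})$. They are square summable, so Lemma \ref{lem:model} applies.
\end{proof}

\section{Linear pencils}\label{sec:pencils}

By a \emph{pencil} we mean a square matrix polynomial of total degree at most one. A \emph{witness} for an $N\times N$ pencil $P$ consists of commuting contractions $T$ on a space $\mc H$, all of spectral radius less than one, and of unit vectors $\xi,\eta\in\mc H^N$ such that
\begin{equation}\label{eq:witness}
\langle P(T)\xi,\eta\rangle>1,\qquad\langle h(T)\xi,\xi\rangle=\langle h(T)\eta,\eta\rangle\quad\text{for all }h\in\C[z].
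\end{equation}
Here $h(T)$ acts on $\mc H^N$ coordinatewise.

\begin{thm}\label{thm:pencil}
Let $\mc R(\tau)$ be the system of Theorem \ref{thm:machine}, in $d$ variables. There are $\kappa>0$ and pencils $P_{\tau,\delta}$ of a fixed size in $d+3$ variables, $\tau\in\mathbb T$, $\delta>0$, such that:
\begin{enumerate}
\item[(i)] if $\delta\le\kappa$, then $\|P_{\tau,\delta}\|_\infty\le1$;
\item[(ii)] if $\mc R(\tau)$ is $L$-rigid, $L\ge1$, and $\delta\le\kappa/L^2$, then $P_{\tau,\delta}\in\mc F$;
\item[(iii)] if $\mc R(\tau)$ has a model, then $P_{\tau,\delta}$ has a witness.
\end{enumerate}
The coefficients of $P_{\tau,\delta}$ are semialgebraic functions of $(\tau,\delta)$. For $\tau\in\mathbb Q(\sqrt{-1})$ and $\delta\in\mathbb Q$, they lie in $\mathbb Q(\sqrt{-1})$ and can be computed from $\tau$ and $\delta$.
\end{thm}

The pencils below can impose a relation $T_ix=x'$ only together with the condition $\|T_ix\|=\|x\|$, which our models need not satisfy. Three new variables $t,w_+,w_-$ serve to get around this. Put $\omega=(w_++w_-)/2$.

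Let $r\ge1$ bound the degrees of the rows of $\mc R(\tau)$. For each monomial row $b$ (a monomial times a unit row) of degree at most $r$, introduce an unknown $v_b$. Define $v_h$, for rows $h$ of degree at most $r$, by linearity. For $\deg b<r$ and $1\le i\le d$, introduce further unknowns $x_b$, $x_{b,i}$, $u_{b,i}$. Consider the following \emph{marked pairs}, each made of a variable and a linear form in the unknowns:
\begin{equation}\label{eq:marks}
\begin{gathered}
(z_i,v_h)\ \ (h\in R_i,\ i\ge1),\qquad(z_i,x_b),\qquad(t,x_{b,i}),\\
(t,u_{b,i}),\qquad(w_\pm,x_b),\qquad(w_\pm,x_{b,i}).
\end{gathered}
\end{equation}
Consider also the \emph{relations}
\begin{equation}\label{eq:rels}
\begin{gathered}
v_h=0\ \ (h\in R_0),\qquad z_ix_b=tx_{b,i},\qquad\omega x_b=v_b,\\
\omega x_{b,i}=u_{b,i},\qquad tu_{b,i}=v_{z_ib}.
\end{gathered}
\end{equation}

Let $\C^N$ have one coordinate for each unknown, the first being $v_g$, and one for each marked pair. Let $D$ be the diagonal matrix whose entry is $1$ at each unknown and the corresponding variable at each marked pair. Let $E\subseteq\C^N$ be the subspace on which the coordinate of each marked pair equals its linear form. Every product of a variable and an unknown in \eqref{eq:rels} comes from a marked pair. So each relation reads $\rho D\xi=0$ on $\xi\in E$, for a constant row $\rho$. Let $F$ be the common kernel of these rows. With $\Pi_E,\Pi_F$ the orthogonal projections, put
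$$P=\Pi_FD\Pi_E\in\mc F,\qquad P_{\tau,\delta}=\Pi_F(D+\delta e_1e_1^*)\Pi_E.$$

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
The statements about coefficients hold because the projections are found by Gaussian elimination.

Let $\nu$ be the exchange family given by Theorem \ref{thm:gauge} for $P$. Identify each unknown with the corresponding row of $\Pi_E$. The row of $\Pi_E$ at a marked pair $(\zeta,u)$ is then $u$, and the factorization of $P$ shows that $\nu_\zeta(u)\le1$. If $\rho\ne0$ is the row of a relation, then $\col(\rho/\|\rho\|,\Pi_F)$ is a contraction, so $\nu_0(\rho D\Pi_E)\le\|\rho\|$. Thus $\nu_0$ is bounded on the difference of the two sides of each relation. This bound, like those that follow, is uniform in $\tau$. By \eqref{eq:exch0}, $\nu_0$ is then bounded on
$$z_iv_b-v_{z_ib}=z_i(v_b-\omega x_b)+\omega(z_ix_b-tx_{b,i})+t(\omega x_{b,i}-u_{b,i})+(tu_{b,i}-v_{z_ib}).$$

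For $h\in\C^{1\times m}[z]$, let $h^\sharp=\sum_eh_ev_e$, where $e$ runs over the unit rows and $h_e$ are the entries of $h$. By induction on the degree, $\nu_0(b^\sharp-v_b)$ is bounded for $\deg b\le r$. Hence there is $C_1\ge1$ such that
$$\nu_i(h^\sharp)\le C_1,\qquad h\in R_i,\quad0\le i\le d.$$
In particular, $\nu_0(z_1v_g)\le C_1$. The seminorms $h\mapsto\nu_i(h^\sharp)/C_1$ form an exchange family. So $\nu_0(v_g)\le C_1L$ if $\mc R(\tau)$ is $L$-rigid.

Let $\kappa=1/(32C_1^2)$. Put $\varepsilon=1/(2C_1)$ in case (i), and $\varepsilon=1/(2C_1L)$ in case (ii). In both cases $\delta\le\varepsilon^2/8$. Consider
$$\Gamma=\tfrac1{\sqrt2}\col(\varepsilon v_g,P,\Pi_E).$$
In case (ii), $\col(\varepsilon v_g,P)\in\mc F$, so $\Gamma\in\mc F$. In case (i), $\col(\varepsilon z_1v_g,P)\in\mc F$. As $|z_1|=1$ on the torus, this gives $\|\Gamma\|_\infty\le1$.

Let $J$ map $(a,\eta,\xi)\in\C\oplus\C^N\oplus\C^N$ to $(\eta,\xi')$, where $\xi'$ is $\xi$ with its first coordinate replaced by $(1+2\delta)(\xi_1+\varepsilon a)/(1+\varepsilon^2)$. It is a contraction, since $(1+2\delta)^2\le1+\varepsilon^2$. We have
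$$J\Gamma=\tfrac1{\sqrt2}\col\big(P,(I+2\delta e_1e_1^*)\Pi_E\big),\qquad P_{\tau,\delta}=\tfrac1{\sqrt2}\begin{bmatrix}I&\Pi_FD\end{bmatrix}J\Gamma.$$
This proves (i) and (ii).

For (iii), let $T$ and $v\in\mc H^m$ be a model. We extend it to a solution of \eqref{eq:rels} in which the variable of each marked pair preserves the norm of its vector. On $\widehat{\mc H}=\mc H\oplus\mc H$, let $z_i$ act as $T_i\oplus T_i$, and let $t(u,u')=(0,u)$. Choose $\theta<1$ larger than the spectral radii of the $T_i$. On the polynomials in $z,t$ that vanish at the origin, take the Hilbert norm in which monomials are orthogonal, those of degree one have norm $1$, and those of degree $l\ge2$ have norm $\theta^{l-2}$. Let $\mc L$ be a direct sum of copies of the completion, one for each $b$ of degree less than $r$. The variables $z_i,t$ act on $\mc L$ as contractions of spectral radius $\theta$. The map
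$$\Omega\colon\mc L\to\widehat{\mc H},\qquad\Omega f=\varepsilon\sum_bf_b(z,t)\cdot\big(b(T)v,0\big),$$
where $\varepsilon>0$ is a new small parameter, intertwines the two actions. By the Cauchy--Schwarz inequality and the choice of $\theta$, it is bounded, with $\|\Omega\|=O(\varepsilon)$.

Let $f^{(1)}$ be the linear part of $f$, and let $\mc L'$ be $\mc L$ with the squared norm
$$\|f^{(1)}\|^2+\tfrac12\|f-f^{(1)}\|^2-\|\Omega f\|^2.$$
For $\varepsilon=0$, the variables $z_i,t$ act on $\mc L'$ with norm $\max\{\theta,2^{-1/2}\}<1$. Fix $\varepsilon>0$ so small that $\mc L'$ is still a Hilbert space on which they are strict contractions. On $\mc L\oplus\widehat{\mc H}\oplus\mc L'$, let $z_i,t$ act diagonally, and put
$$w_\pm(f,u,f')=(0,\Omega f,\pm f).$$
These two contractions preserve the norms of linear elements of $\mc L$. They commute with $z_i$ and $t$, and every product of two of them is zero. Denote the resulting $(d+3)$-tuple again by $T$, keeping the notation $b(T)v$ for vectors of the original model.

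Let $x_b$ and $x_{b,i}$ be the monomials $t$ and $z_i$ in the $b$-th summand of $\mc L$, and let
$$v_b=\varepsilon\big(0,b(T)v\big),\qquad u_{b,i}=\varepsilon\big((z_ib)(T)v,0\big).$$
These vectors satisfy \eqref{eq:rels}, and the variable of each pair in \eqref{eq:marks} preserves the norm of its vector. They therefore define a vector $\xi$ with $\Pi_E\xi=\xi$ and $\xi_1=v_g\ne0$, such that $\eta=D(T)\xi$ satisfies $\Pi_F\eta=\eta$ and $\|\eta\|=\|\xi\|$. Normalize both norms to be $1$. Then
$$\langle P_{\tau,\delta}(T)\xi,\eta\rangle=1+\delta\|\xi_1\|^2>1.$$
The contraction $P(T)$ maps $\xi$ to $\eta$, so $P(T)^*\eta=\xi$. Hence
$$\langle h(T)\eta,\eta\rangle=\langle P(T)h(T)\xi,\eta\rangle=\langle h(T)\xi,\xi\rangle$$
for every scalar polynomial $h$.
\end{proof}

\section{Multi-affine cubics and the von Neumann inequality}\label{sec:scalar}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
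For every counter machine, there are an integer $d$ and a computable sequence of multi-affine polynomials $f_n\in\mathbb Q[z_1,\ldots,z_d]$ of total degree at most three, with $f_n(0)=0$ and $\|f_n\|_\infty=1$, such that:
\begin{enumerate}
\item[(i)] if the machine accepts $n$, then $f_n\in\mc F$, so that $\|f_n\|_{\mc A}=1$;
\item[(ii)] if the machine rejects $n$, then $\|f_n\|_{\mc A}>1$.
\end{enumerate}
\end{thm}

It remains to pass from pencils to scalar polynomials. Given a pencil $P$, take real and imaginary parts of its coefficients and form
$$\widehat P=1\oplus\begin{bmatrix}\re P&-\im P\\\im P&\re P\end{bmatrix}.$$
A constant unitary conjugates the second summand to $P\oplus\bar P$, where $\bar P$ has the conjugate coefficients. Let $m$ now denote the size of $\widehat P$, and let $\mc W$ be the group of $m\times m$ signed permutation matrices. It satisfies
\begin{equation}\label{eq:orth}
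\frac m{|\mc W|}\sum_{W\in\mc W}W_{jk}W_{j'k'}=\delta_{jj'}\delta_{kk'}.
\end{equation}
Introduce new variables $u_W,w_W$ for $W\in\mc W$, and set
$$f_P=\tr\big(\mathbf u^\top\widehat P(z)\mathbf w\big),\qquad\mathbf u=\frac{\sqrt m}{|\mc W|}\sum_Wu_WW,\qquad\mathbf w=\frac{\sqrt m}{|\mc W|}\sum_Ww_WW.$$
This is a multi-affine polynomial of total degree at most three, and $f_P(0)=0$. Its coefficients are rational if those of $P$ lie in $\mathbb Q(\sqrt{-1})$.

\begin{lem}\label{lem:scalar}
If $\|P\|_\infty\le1$, then $\|f_P\|_\infty=1$. If $P\in\mc F$, then $f_P\in\mc F$. If $P$ has a witness, then $\|f_P\|_{\mc A}>1$.
\end{lem}

\begin{proof}
By \eqref{eq:orth}, the column of all entries of $\mathbf w$ is a constant coisometry times the column $(w_W/\sqrt{|\mc W|})_W$. It thus belongs to $\mc F$, and the same holds for $\mathbf u$. Since $f_P$ is the product of the row of entries of $\mathbf u$, the matrix $I_m\otimes\widehat P$, and the column of entries of $\mathbf w$, we get the second assertion, and $\|f_P\|_\infty\le\|\widehat P\|_\infty$. At the point $u_W=w_W=\sum_kW_{1k}=\pm1$, we have $\mathbf u_{jk}=\mathbf w_{jk}=\delta_{1j}/\sqrt m$, and so $f_P=1$. This proves the first assertion.

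Suppose that $P$ has a witness. Then so does the second summand of $\widehat P$; call it $T,\xi',\eta'$. Enlarge the space $\mc H$ by an orthogonal unit vector $o$ on which $T=0$. In $\mc K=\mc H^m$, put
$$\xi=\big(\sqrt{1-\varepsilon^2}\,o,\ \varepsilon\xi'\big),\qquad\eta=\big(\sqrt{1-\varepsilon^2}\,o,\ \varepsilon\eta'\big).$$
For $0<\varepsilon<1$, this is a witness for $\widehat P$. Write $\mu(h)=\langle h(T)\xi,\xi\rangle=\langle h(T)\eta,\eta\rangle$.

Choose $\theta<1$ larger than the spectral radii of the $T_i$. For $h=\sum h_\alpha z^\alpha$, put $|h|_\theta^2=\sum|h_\alpha|^2\theta^{2|\alpha|}$ and $h^\circ=h-h(0)$. Then $\|h(T)\|\le C|h|_\theta$, and therefore
$$|\mu(h)-h(0)|\le C\varepsilon^2|h^\circ|_\theta,\qquad\max\{\|h^\circ(T)\xi\|,\|h^\circ(T)^*\eta\|\}\le C\varepsilon|h^\circ|_\theta.$$
Let $\mc E$ be the completion of $\C[z]$ in the norm given by $\|h\|_{\mc E}^2=|\mu(h)|^2+|h^\circ|_\theta^2$. We have $\|1\|_{\mc E}=1$, and $\|h\|_{\mc E}/|h|_\theta\to1$ uniformly in $h$ as $\varepsilon\to0$. Fix $\varepsilon\le1/C$ so small that multiplication by each $z_i$ is contractive on $\mc E$. The component of $h(T)\xi$ along $\xi$ is $\mu(h)\xi$, and the orthogonal component has norm at most $\|h^\circ(T)\xi\|$. The same argument applies to $h(T)^*\eta$. Hence
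$$\|h(T)\xi\|\le\|h\|_{\mc E},\qquad\|h(T)^*\eta\|\le\|h\|_{\mc E}.$$

Let $\dagger$ denote dual spaces and transposed maps, and let $z_i$ act on $\mc E^\dagger$ and $\mc K^\dagger$ by transposition. By the last inequalities, the maps
$$A_W\colon\mc E\to\mc K,\ \ h\mapsto h(T)W^\top\xi,\qquad B_W\colon\mc E\to\mc K^\dagger,\ \ h\mapsto\langle h(T)\,\cdot\,,W^\top\eta\rangle,$$
are contractions. They intertwine the actions of $z$. On $\mc E\oplus\mc K\oplus\mc K^\dagger\oplus\mc E^\dagger$, let $z$ act diagonally, and let $w_W$ and $u_W$ act as
$$\begin{bmatrix}0&0&0&0\\A_W&0&0&0\\0&0&0&0\\0&0&A_W^\dagger&0\end{bmatrix}\quad\text{and}\quad\begin{bmatrix}0&0&0&0\\0&0&0&0\\B_W&0&0&0\\0&B_W^\dagger&0&0\end{bmatrix},$$
respectively. These are contractions commuting with $z$, and $w_Vw_W=u_Vu_W=0$. Both $u_Vw_W$ and $w_Wu_V$ send $h\in\mc E$ to the functional
$$h'\mapsto\langle(hh')(T)W^\top\xi,V^\top\eta\rangle,$$
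and vanish on the other summands. So all these contractions commute.

Evaluate $f_P$ at this tuple, apply it to $1\in\mc E$, and evaluate the resulting functional at $1$. The result is
$$\frac m{|\mc W|^2}\sum_{V,W}\sum_{i,j,k}V_{ik}W_{jk}\big\langle\widehat P_{ij}(T)W^\top\xi,V^\top\eta\big\rangle.$$
By \eqref{eq:orth}, $\sum_WW_{jk}W^\top\xi=\frac{|\mc W|}m\,e_k\otimes\xi_j$, and likewise for $\eta$. The sum thus equals $\langle\widehat P(T)\xi,\eta\rangle>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C$ and $\kappa$ be as in Theorems \ref{thm:machine} and \ref{thm:pencil}, and fix a positive rational $\delta_0\le\kappa/C^2$. Put $f_n=f_P$, where $P=P_{\tau,\delta}$ with $\tau=q^n$ and $\delta=\delta_025^{-n}$. The two theorems and Lemma \ref{lem:scalar} give all the assertions.
\end{proof}

There are disjoint recursively enumerable sets such that no decidable set contains one and misses the other \cite[Section 7.7]{Rogers}. Also, every partial recursive function $\phi$ is computed by a two-counter machine, in the form $2^n\mapsto2^{\phi(n)}$ \cite[Chapter 14]{Minsky}. Hence there is a two-counter machine $\mathfrak M$ such that no decidable set contains all its accepted inputs and none of its rejected inputs. Theorem \ref{thm:main} for $\mathfrak M$ gives the following, once denominators are cleared.

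\begin{cor}\label{cor:vN}
For every sufficiently large $d$, no algorithm decides whether a multi-affine polynomial in $\mathbb Z[z_1,\ldots,z_d]$ of total degree at most three satisfies the von Neumann inequality.
\end{cor}

\begin{cor}\label{cor:semialg}
For every sufficiently large $d$, the Schur--Agler polynomials in $d$ variables of total degree at most three do not form a semialgebraic set. In particular, they do not form the projection of a spectrahedron, and they are not singled out by testing $\|f(T)\|\le1$ on matrices of any fixed size.
\end{cor}

\begin{proof}
Take a machine that accepts the even numbers and rejects the odd ones. If the set in question were semialgebraic, then, by the Tarski--Seidenberg theorem, so would be
$$\{\tau\in\mathbb T\colon\|f_{P_{\tau,\delta}}\|_{\mc A}\le1\text{ for some }\delta>0\}.$$
This set contains $q^n$ for even $n\ge0$ and omits it for odd $n>0$. So it is dense and has a dense complement, which is impossible for a finite union of arcs and points. The other two descriptions would also give semialgebraic sets.
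\end{proof}

\begin{rem}
For $\mathfrak M$, the pencils $\widehat P$ have rational coefficients, supremum norm one, and $10\cdot2+4$ variables. Thus \eqref{eq:vN} is undecidable for pencils of a fixed size in $24$ variables.
\end{rem}

\begin{rem}\label{rem:strict}
Every polynomial with $\|f\|_{\mc A}<1$ lies in $\mc F$ \cite{BP}, and $\|f\|_{\mc A}>1$ is always detected by matrices \cite{KneseNil}. For given sizes, the existence of a factorization, or of such matrices, is decidable by Tarski's theorem \cite{Tarski}. So $\|f\|_{\mc A}$ can be computed to any precision, and only the exact comparison is undecidable. The same search shows that $\mc F$ cannot contain all polynomials with $\|f\|_{\mc A}\le1$. Thus \cite[Lemma 3.1]{GKW} should be read with a strict inequality. We do not use that lemma.
\end{rem}

\section{Contractive determinantal representations}\label{sec:det}

For a polynomial $f(z)$ with $f(0)=0$ and $\|f\|_\infty\le1$, and two new variables $s_1,s_2$, put
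$$p_f=1-\tfrac13\big(s_1+s_2+f+s_1s_2+s_1f+s_2f\big)+s_1s_2f.$$
Expansion in principal minors gives
\begin{equation}\label{eq:pf}
p_f=\det\big(I-K_0\diag(s_1,s_2,f)\big),\qquad K_0=\frac13\begin{bmatrix}1&-2&-2\\-2&1&-2\\-2&-2&1\end{bmatrix}.
\end{equation}
Since $K_0$ is unitary and $|f|<1$ in the open polydisk, $p_f$ is semi-stable. Clearly $p_f(0)=1$.

\begin{thm}\label{thm:det}
If $f\in\mc F$, then $p_f$ has a contractive determinantal representation. If $p_f$ has such a representation, then $\|f\|_{\mc A}\le1$.
\end{thm}

\begin{proof}
If $f\in\mc F$, then $K_0\diag(s_1,s_2,f)$ has a factorization \eqref{eq:prod}. We follow the proofs of \cite[Theorems 2.1 and 3.2]{GKW}. Place $C_0,\ldots,C_{t-1}$ on the block superdiagonal of a matrix $G$, and $C_t$ in its lower left corner. Then $G$ is a contraction, and taking Schur complements gives $p_f=\det(I-G(I\oplus L_1\oplus\cdots\oplus L_t))$. After a permutation of coordinates,
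$$p_f=\det\begin{bmatrix}I-G_{11}&-G_{12}Z\\-G_{21}&I-G_{22}Z\end{bmatrix}.$$
At the origin this gives $\det(I-G_{11})=1$. Hence $p_f=\det(I-KZ)$ with $K=G_{22}+G_{21}(I-G_{11})^{-1}G_{12}$. For $x=(I-G_{11})^{-1}G_{12}u$, we have $G(x,u)=(x,Ku)$, so $K$ is a contraction.

Conversely, let $p_f=\det(I-K(S\oplus Z))$ with $K$ a contraction. Here $Z$ contains the variables $z$, and $S=s_1\Pi+s_2(I-\Pi)$ for a coordinate projection $\Pi$. For $z\in\mathbb D^d$ and all $s_1,s_2\in\C$,
\begin{equation}\label{eq:split}
p_f=\det(I-K_{22}Z)\det(I-H(z)S),\qquad H(z)=K_{11}+K_{12}Z(I-K_{22}Z)^{-1}K_{21}.
\end{equation}
As the transfer function of a contraction, $H$ is Schur--Agler \cite{Agler}. Setting $z=0$ and $s_1=s_2=s$ gives
$$\det(I-sK_{11})=(1-s)(1+s/3).$$
So $1$ is a simple eigenvalue of $K_{11}$, and there is no other unimodular eigenvalue. Let $\xi$ be a corresponding unit eigenvector. Since $K$ is a contraction, $(\xi,0)$ is fixed by $K$ and $K^*$. Thus $H=1\oplus H_1$ with respect to $\C\xi\oplus\xi^\perp$. The matrix $H_1(0)$ has no unimodular eigenvalue, and by the maximum principle neither does any $H_1(z)$. The functions
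$$\Psi=(I+H_1)(I-H_1)^{-1},\qquad A=(I-H)(I+H)^{-1}=0\oplus\Psi^{-1}$$
are therefore analytic on $\mathbb D^d$, and $\re\Psi(T)\ge0$ for all commuting strict contractions $T$.

Substitute $s_j=(1-x_j)/(1+x_j)$, and put $X=x_1\Pi+x_2(I-\Pi)$ and $\Phi=(1+f)/(1-f)$. Then
\begin{gather*}
I-HS=2(I+A)^{-1}(A+X)(I+X)^{-1},\\
3p_f=(1-s_1)(1-s_2)(1-f)\Big(\frac1{x_1}+\frac1{x_2}+\Phi\Big).
\end{gather*}
Fix $z\in\mathbb D^d$. By \eqref{eq:split}, $\det(A+X)$ vanishes along the curve
$$x_1=x,\qquad x_2=-\frac x{1+\Phi x}=-x+\Phi x^2+O(x^3),$$
for small $x\ne0$. Let $a=\|\Pi\xi\|^2$ and $\eta=\Pi\xi-a\xi\in\xi^\perp$; neither depends on $z$. The block of $A+X$ on $\xi^\perp$ is $\Psi^{-1}+O(x)$, so it is invertible and its Schur complement vanishes:
$$0=ax_1+(1-a)x_2-(x_1-x_2)^2\langle\Psi\eta,\eta\rangle+O(x^3).$$
The terms of first order give $a=\frac12$. Those of second order then give
$$\Phi(z)=8\langle\Psi(z)\eta,\eta\rangle.$$
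Hence $\re\Phi(T)\ge0$, that is, $\|f(T)\|\le1$, for all commuting strict contractions $T$.
\end{proof}

\begin{cor}\label{cor:det}
For every sufficiently large $d$, no algorithm decides whether a semi-stable multi-affine $p\in\mathbb Q[z_1,\ldots,z_d]$ of total degree at most five, with $p(0)=1$, admits a representation \eqref{eq:repr}. For those $p$ that do, the minimal size of $K$ is not bounded by any computable function of $p$.
\end{cor}

\begin{proof}
Let $f_n$ be the polynomials of Theorem \ref{thm:main} for $\mathfrak M$. The polynomials $p_{f_n}$ are of the stated kind. By Theorem \ref{thm:det}, $p_{f_n}$ admits \eqref{eq:repr} if $\mathfrak M$ accepts $n$, and does not if $\mathfrak M$ rejects $n$. This proves the first assertion. The existence of a representation of a given size is decidable by Tarski's theorem, so a computable bound on the size would yield an algorithm.
\end{proof}

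\end{document}
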